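# Convergence of finite element approximations of diffusion in a log-correlated Whittle–Matérn medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator $-\nabla\cdot e^{\gamma\phi}\nabla$ on the torus when $\phi$ is a Whittle–Matérn field of smoothness zero, so that the coefficient is not a function. In two dimensions its lowest order discretization is the random walk driven by the discrete Gaussian free field, for which the existence of a scaling limit is an open problem. We prove that the limit exists when $\gamma$ is small. After multiplication by deterministic constants, the discrete Green operators converge in norm, without passing to subsequences, and the walks converge to a reversible Markov process with continuous paths. The proof applies to a class of log-correlated fields in every dimension $d\ge2$.

## 1. Introduction

We consider elliptic equations of the form
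$$-\nabla\cdot(e^{\gamma\phi}\nabla u)=f,\qquad \phi=(I-\Delta)^{-d/4}W,\tag{1.1}$$
where $W$ is white noise on $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\ge2$, and $\gamma>0$ is a parameter. The field $\phi$ is a log-correlated distribution, and for $d=2$ it is the massive Gaussian free field. Equation (1.1) therefore has no classical meaning. We ask whether its discretizations converge.

If the exponent $d/4$ is replaced by $d/4+\nu/2$ with $0<\nu<1$, then (1.1) is the lognormal diffusion problem of groundwater modelling. The finite element rates proved for it in [10, 15] tend to zero with $\nu$. Quantitative homogenization is available for lognormal coefficients with integrable covariance [11]. In (1.1), however, every scale carries the same amount of disorder, and there is no separation of scales.

For $d=2$, discretizing the field and the equation on a grid of size $h$ gives the network with conductances
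$$a_h(x,y)=e^{\gamma(\phi_h(x)+\phi_h(y))/2},\qquad \phi_h=(I-\Delta_h)^{-1/2}\pi_hW.\tag{1.2}$$
Here $\phi_h$ is the discrete Gaussian free field. Dynamics in such a landscape were studied in physics in [9]. Biskup, Ding and Goswami [8] proved recurrence, found the exponent of the return probability and obtained subdiffusive bounds for the walk on $\mathbb Z^2$. Ding and Wang [12] proved tightness for small $\gamma$, for a regularized version of the model. This yields limits along subsequences. As far as we know, convergence has not been established for any $\gamma>0$. The problem differs from that of Liouville Brownian motion [13], which is a time change of Brownian motion, because the conductances alter the harmonic functions.

Our discretization of the field follows the treatment of Whittle–Matérn noise by Auestad, Fuglstad, Jakobsen and Lang [5]. They apply a negative power of the *discrete* operator to projected white noise, as in (1.2), and write that power as an integral over scales. They then estimate the error in the noise only in a weak norm, which suffices because the heat semigroup is smoothing. The field in (1.1) is, up to a constant, the stationary solution of their equation at the endpoint which they exclude. We also use a weak norm, but here the noise enters the principal part and we need a different one. We test one scale of the noise against products of gradients of harmonic functions. Modulo a deterministic constant, the resulting norm contracts from each scale to the next.

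Our main results are the following:

1. Up to a deterministic factor, the scales of the field below $2^{-n}$ change the Green operator by $O(2^{-\vartheta n})$, uniformly in $h$ (Theorem 3.1(a)).
2. The normalized Green operators converge to a nondegenerate limit, which is also the limit of continuum regularizations of (1.1) (Theorem 3.1(b)).
3. The random walks converge in path space (Corollary 3.2).

All results require $\gamma$ to be small, and the threshold is not explicit. We work on the torus with dyadic $h$. Our walk has variable speed and starts from the uniform distribution, whereas the walks in [8] jump at a constant rate.

The a priori estimates, Lemmas 4.1–4.3, adapt the subadditivity method of Armstrong and Smart [4] (see also [3]) and the coarse-grained ellipticity of Armstrong and Kuusi [2]. Iterating homogenization over infinitely many weakly disordered scales is an idea of Armstrong, Bou-Rabee and Kuusi [1]. We also use the div–curl argument of Murat and Tartar, Widman's hole filling, and the analytic norms with large field weights that are common in rigorous renormalization [7]. The new step is the contraction in Lemma 4.6.

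Section 2 contains the assumptions and the coarse-grained matrices. Section 3 describes the scheme and states the results, and Section 4 proves Theorem 3.1. Appendix A verifies the assumptions for (1.2), and Appendix B proves Corollary 3.2.

## 2. Preliminaries and notation

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $H$ for the mean zero functions in $L^2(\mathbb T)$. Distances and Lipschitz constants refer to the maximum norm. The constant $C$ may change from line to line, and never depends on $h$, $n$ or $\gamma$.

Let $h=2^{-N}$, $N\ge2$. The grid $h\mathbb Z^d/\mathbb Z^d$ divides $\mathbb T$ into closed *cells*. A *cube* is a closed cube with vertices on the grid and side $2^kh$. An *edge field* is a real or complex function on the edges. A continuous function defines an edge field by evaluation at midpoints. A vector $\ell$ defines the edge field equal to $\ell_i$ on edges parallel to $e_i$. For a grid function $v$ and the edge $e=(x,x+he_i)$ we put $Dv(e)=h^{-1}(v(x+he_i)-v(x))$.

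For a union $U$ of cells and a positive edge field $a$, set
$$\int_U^hF=2^{1-d}h^d\sum_{\text{cells }c\subset U}\ \sum_{e\subset c}F(e),\qquad \mathcal E_U(v;a)=\int_U^ha|Dv|^2,\qquad \mathcal E^*_U(F;a)=\int_U^ha^{-1}|F|^2 .$$
We omit $a$ when it is clear. The vector $\langle F\rangle_U$ is defined by $\ell\cdot\langle F\rangle_U=|U|^{-1}\int^h_U\ell F$. In particular, $\langle Dv\rangle_U$ is the mean gradient of the multilinear interpolant of $v$. We call $F$ *solenoidal* in $U$ if $\int_U^hFD\varphi=0$ whenever $\varphi$ vanishes on $\partial U$. We call $u$ *$a$-harmonic* if $aDu$ is solenoidal, and use this term for complex $a$ too.

### The random field

**Assumption 2.1.** For each $h=2^{-N}$ we are given independent real Lipschitz random fields $\xi_{h,0},\dots,\xi_{h,N}$ on $\mathbb T$, called layers, with the following properties.

- **(L1)** The law of $\xi_{h,n}$ is invariant under grid translations and under permutations and reflections of the coordinates.
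- **(L2)** The restrictions of $\xi_{h,n}$ to two sets at distance greater than $3\cdot2^{-n}$ are independent.
- **(L3)** $\mathbb E\exp(\sup_\square|\xi_{h,n}|+2^{-n}\operatorname{Lip}_\square\xi_{h,n})\le C_0$ for every cube $\square$ of side $2^{-n}$.
- **(L4)** For fixed $n$, $\xi_{h,n}$ converges in probability in $C(\mathbb T)$ to a field $\xi_n$ as $h\to0$.

We put $\phi_{h,n}=\sum_{i\le n}\xi_{h,i}$ and $\phi_{0,n}=\sum_{i\le n}\xi_i$. Covering $\mathbb T$ by cubes of side $2^{-n}$ and using independence gives
$$\mathbb E\exp\Big(\sup_{\mathbb T}\sum_{i\le n}|\xi_{h,i}|\Big)\le2^{nd}C_0^{n+1}.\tag{2.1}$$

In (1.2), $\Delta_h$ is the five-point Laplacian and $\pi_h$ averages over the squares of side $h$ centred at the grid points. The next lemma is proved in Appendix A.

**Lemma 2.2.** *Let $d=2$. On an extension of the probability space there are layers satisfying Assumption 2.1 such that $\phi_{h,N}$ is the bilinear interpolant of the field $\phi_h$ in (1.2).*

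**Remark 2.3.** In any dimension, the field in (1.1) has the law of a sum of smooth independent layers $\xi_n$ with covariances $c_d\int_{J_n}s^{d-1}F(s\sqrt{I-\Delta})\,ds$. Here $F$ is as in Appendix A, $J_0=(1/2,\infty)$, and $J_n=(2^{-n-1},2^{-n}]$ for $n\geq1$. Finite propagation speed gives (L2), and $\xi_{h,n}=\xi_n$ satisfies Assumption 2.1.

### Coarse-grained matrices

For a cube $\square$ of side at most $1/2$, define symmetric matrices by
$$\ell\cdot\mathbf A(\square)\ell=\min_{v=\ell\cdot x\text{ on }\partial\square}\frac{\mathcal E_\square(v)}{|\square|},\qquad \ell\cdot\mathbf B(\square)\ell=\max_v\Big(2\ell\cdot\langle Dv\rangle_\square-\frac{\mathcal E_\square(v)}{|\square|}\Big).$$
The optimizers $X^\square_\ell$ and $Y^\square_\ell$ are $a$-harmonic and linear in $\ell$. Put $J(\square)=\operatorname{tr}(\mathbf A+\mathbf B)-2d$. For an edge put $J(e)=a(e)+a(e)^{-1}-2$, and say that it has side $h$. For a cube $Q$ let
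$$\mathcal J(Q)=\mathcal J(Q;a)=\max_\square\Big(\frac{\operatorname{side}\square}{\operatorname{side}Q}\Big)^{1/4}J(\square),$$
where $\square$ runs over the dyadic subcubes and the edges of $Q$. For $a=1$ we have $\mathcal J=0$.

**Lemma 2.4.** *The following hold.*

*(a) $\langle DX_\ell\rangle_\square=\ell$, $\langle DY_\ell\rangle_\square=\mathbf B\ell$, and*
$$|\square|^{-1}\mathcal E_\square(X_\ell-Y_{\ell'})=\ell\cdot\mathbf A\ell+\ell'\cdot\mathbf B\ell'-2\ell\cdot\ell'.$$
*Hence $\mathbf A\ge\mathbf B^{-1}$ and $J\ge0$, and $\mathbf A,\mathbf B\to I$ when $J\to0$.*

*(b) For all $v$ and all solenoidal $F$,*
$$|\langle Dv\rangle_\square|^2\le|\mathbf B|\frac{\mathcal E_\square(v)}{|\square|},\qquad|\langle F\rangle_\square|^2\le|\mathbf A|\frac{\mathcal E^*_\square(F)}{|\square|},$$
$$\Big|\frac1{|\square|}\int^h_\square aDX_\ell Dv-\ell\cdot\langle Dv\rangle_\square\Big|^2\le J|\ell|^2\frac{\mathcal E_\square(v)}{|\square|}.$$

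*(c) If $Q$ is partitioned into cubes $\square$, then*
$$\sum_\square\mathcal E_\square(X^Q_\ell-X_\ell^\square)=\sum_\square|\square|\,\ell\cdot(\mathbf A(\square)-\mathbf A(Q))\ell,$$
*and likewise for $Y$ and $\mathbf B$. In particular, $J(Q)$ is at most the average of the $J(\square)$.*

*(d) If $|\log m|\le S$ on $Q$, then $\mathcal J(Q;ma)\le e^S\mathcal J(Q;a)+2d(e^S-1)$.*

*Proof.* We have $\int_\square^haDY_\ell Dv=|\square|\,\ell\cdot\langle Dv\rangle_\square$ for all $v$, and $\int^h_\square FDX_\ell=\int^h_\square F\ell$ for solenoidal $F$. Expanding squares and applying the Cauchy–Schwarz inequality gives (a)–(c). In (c), note that the $X_\ell^\square$ glue to a competitor for $X^Q_\ell$. For (d), both $\mathbf A$ and $\mathbf B$ grow by at most the factor $e^S$. ∎

## 3. Numerical method and convergence results

Identify grid functions with functions that are constant on the cubes of side $h$ centred at the grid points. For $f\in H$, let $G_h[a]f$ be the grid function $u$ of mean zero satisfying
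$$\int_{\mathbb T}^haDuDv=(f,v)\quad\text{for all grid functions }v.$$
This is the nearest neighbour scheme, that is, the multilinear finite element method with quadrature. Let $G_0[a]$ be the inverse of $-\nabla\cdot a\nabla$ on $H$. For $h\ge0$ define
$$G_{h,n}=\rho_{h,n}\,G_h[e^{\gamma\phi_{h,n}}],$$
where the constant $\rho_{h,n}$ is fixed by $\mathbb E(f_0,G_{h,n}f_0)=1$ with $f_0(x)=\cos2\pi x_1$. The operator $G_h:=G_{h,N}$ contains all layers. In the setting of Lemma 2.2 it is the normalized Green operator of the network (1.2).

**Theorem 3.1.** *Suppose Assumption 2.1 holds. There are $\gamma_0,\vartheta,C>0$, depending only on $d$ and $C_0$, such that the following holds for $0\le\gamma\le\gamma_0$.*

*(a) For all $h=2^{-N}$ and $0\le n\le N$,*
$$\|G_h-G_{h,n}\|_{L^2(\Omega;L(H))}\le C2^{-\vartheta n},\qquad|\log\rho_{h,n}|\le C(1+\gamma n).$$

*(b) There is a random operator $G$ such that*
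$$\lim_{h\to0}\|G_h-G\|_{L^2(\Omega;L(H))}=0,\qquad\|G_{0,n}-G\|_{L^2(\Omega;L(H))}\le C2^{-\vartheta n}.$$
*Almost surely, $G$ is compact and selfadjoint, and $(f,Gf)>0$ for every nonzero $f\in H$.*

The limit depends only on the fields $\xi_n$, and not on their discretization. For the network (1.2), each $G_h$ is a function of $W$, and therefore so is $G$.

Let $Z^h$ be the random walk that starts from the uniform distribution on the grid and crosses an edge $e$ at rate $h^{-2}\rho_{h,N}^{-1}e^{\gamma\phi_{h,N}(e)}$.

**Corollary 3.2.** *After decreasing $\gamma_0$, the law of $Z^h$ given the layers converges in probability, in the weak topology of measures on $D([0,\infty);\mathbb T)$. The limit is the law of a stationary reversible Markov process with continuous paths, whose generator on $H$ is $-G^{-1}$.*

## 4. Proof of Theorem 3.1

We change the unit of length freely, and $h$ then denotes the rescaled mesh size. Unit cubes have integer vertices. In Lemmas 4.1–4.5, grid functions are identified with their multilinear interpolants. We write $\bar F$ for the vector field equal to $\langle F\rangle_c$ on each cell $c$, and $\Pi_j$ for averaging over dyadic cubes of side $2^{-j}$.

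The first lemma shows that $\mathcal J$ can replace the ellipticity constants if gradients and fluxes are measured in a negative norm.

**Lemma 4.1.** *Let $U$ be a cube, or the region between two concentric cubes, made up of unit cubes. Let $\hat U$ be its convex hull, and let $K=2d+\max\mathcal J(\square)$ over the unit cubes of $U$. Let $v$ have mean zero on $U$, and let $F$ be solenoidal in $\hat U$. Then, for $m\ge0$ and with constants depending on $U$,*
$$\|v\|_{H^{3/4}(U)}\le C\|\Pi_m\nabla v\|_{L^2(U)}+C2^{-m/8}(K\mathcal E_U(v))^{1/2},\tag{4.1}$$
$$\|v\|^2_{H^{3/4}(U)}\le CK\mathcal E_U(v),\qquad\|\bar F\|^2_{H^{-1/4}(U)}\le CK\mathcal E^*_U(F).\tag{4.2}$$
*If $\eta$ is smooth, vanishes near $\partial\hat U$, and $\nabla\eta$ is supported in the interior of $U$, then*
$$\Big|\int^h_{\hat U}\eta FDv+\int_Uv\,\bar F\cdot\nabla\eta\Big|\le C_\eta h^{3/4}K\,(\mathcal E_U(v)\mathcal E^*_U(F))^{1/2},\tag{4.3}$$
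*and $|\int_U\bar F\cdot\nabla\eta|\le C_\eta h^{3/4}(K\mathcal E_U^*(F))^{1/2}$.*

*Proof.* The edge terms in $\mathcal J$ give
$$\int^h_U|Dv|^2\le Ch^{-1/4}K\mathcal E_U(v),\qquad\int_U^h|F|^2\le Ch^{-1/4}K\mathcal E_U^*(F).\tag{4.4}$$
Using Lemma 2.4(b) when $2^{-j}\ge h$, and (4.4) otherwise, we obtain
$$\|\Pi_j\nabla v\|_{L^2}^2\le C2^{j/4}K\mathcal E_U(v),\qquad\|\Pi_j\bar F\|^2_{L^2}\le C2^{j/4}K\mathcal E_U^*(F).$$
Since $\|\varphi-\Pi_j\varphi\|_{L^2}\le C2^{-j/4}\|\varphi\|_{H^{1/4}}$, duality gives
$$\|g\|_{H^{-1/4}}\le C\|\Pi_mg\|_{L^2}+C\sum_{j>m}2^{-j/4}\|\Pi_jg\|_{L^2}.$$
Together with Nečas' inequality $\|v\|_{H^{3/4}}\le C\|\nabla v\|_{H^{-1/4}}$, valid on the connected Lipschitz domain $U$, this proves (4.1) and (4.2).

For (4.3), expand $\int^h_{\hat U}FD(\eta v)=0$ by the discrete product rule. On each cell of $U$, replacing edge values by point values costs $O(h)|F|(|v|+|Dv|)$. There is no error on the other cells, where $\eta$ is constant. Now apply (4.2) and (4.4). The last bound follows in the same way from $\int^h_{\hat U}FD\eta=0$. ∎

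The next lemma is a homogenization result which is uniform over a class of media. Put $p_0=8d$, and let $\square_r$ denote a cube of side $r$.

**Lemma 4.2.** *For every $\delta>0$ there is a power of two $R=R(\delta,d)$ with the following property. Let $a$ be a random positive edge field with the invariances in (L1), range of dependence $3$, and $\|\mathcal J(\square_1)\|_{p_0}\le1$. Then there is a constant $\bar a>0$ such that $\|\mathcal J(\square_R;a/\bar a)\|_{p_0}\le\delta$.*

*Proof.* Bounding the maximum in $\mathcal J$ by a sum gives
$$\|\mathcal J(\square_{2^k})\|_{p_0}^{p_0}\le\sum_{j=0}^k2^{-jd}\|J(\square_{2^{k-j}})\|_{p_0}^{p_0}+2^{-kd}\|\mathcal J(\square_1)\|_{p_0}^{p_0}.\tag{4.5}$$
By subadditivity the right side is at most $C$. By symmetry, $\mathbb E\mathbf A(\square_{2^k})=A_kI$ and $\mathbb E\mathbf B(\square_{2^k})=B_kI$. Lemma 2.4 shows that these scalars are nonincreasing in $k\geq0$, lie in $[1/3,3]$, and satisfy $A_kB_k\ge1$.

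Fix $m\ge2$ and $k\ge2m$, and put $\tau=A_{k-2m}-A_k+B_{k-2m}-B_k$. We claim that
$$A_k-B_k^{-1}\le C(2^{-m/8}+2^{m/4}\tau^{1/2}).\tag{4.6}$$
Rescale $\square_{2^k}$ to the unit cube $Q$, so that $h\le2^{-2m}$. Let $K=2d+\mathcal J(Q)$ and $u=X^Q_{e_1}-Y^Q_{e_1/B_k}$, normalized to have mean zero. Then $\mathcal E_Q(u)\le CK$. Define $u^\square$ in the same way, with the same two vectors, on each subcube $\square$ of side $2^{-2m}$. By Lemma 2.4(c), the defect $V=\sum_\square\mathcal E_\square(u-u^\square)$ satisfies $\mathbb EV\le C\tau$. By Lemma 2.4(a) and monotonicity,
$$\mathbb E\,\mathcal E_\square(u^\square)\ge|\square|(A_k-B_k^{-1}).$$
Let $\eta\ge0$ be a cutoff function in $Q$ which equals one on the concentric cube of side $1/2$. It follows that
$$A_k-B_k^{-1}\le C\,\mathbb E\int^h_Q\eta a|Du|^2+C\tau.$$
Lemma 4.1 with $F=aDu$ gives
$$\int_Q^h\eta a|Du|^2\le CK\|\Pi_m\nabla u\|_{L^2}+C2^{-m/8}K^2.$$

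The mean of $\nabla u$ on $\square$ is the sum of $e_1-\mathbf B(\square)e_1/B_k$ and $\langle D(u-u^\square)\rangle_\square$. The first terms have expectation $O(\tau)$, bounded variance and finite range of dependence. Their contribution to $\Pi_m\nabla u$ is therefore $O(\tau+2^{-md/2})$ in $L^2(\Omega\times Q)$. By Lemma 2.4(b), the second terms contribute at most $(2^{m/2}KV)^{1/2}$ in $L^2(Q)$. Since $\|K\|_{p_0}\le C$, the Cauchy–Schwarz inequality gives (4.6).

Among $k=2m,4m,\dots,2mj$ there is one with $\tau\le6/j$. Given $\delta'>0$, choose first $m$ and then $j$ large. By monotonicity, $A_{k_0}B_{k_0}\le1+\delta'$ for $k_0=2mj$, which depends only on $\delta'$ and $d$. With $\bar a=(A_{k_0}/B_{k_0})^{1/2}\in[1/3,3]$ we get $\mathbb EJ(\square_{2^{k_0}};a/\bar a)\le d\delta'$. Subadditivity and the Marcinkiewicz–Zygmund inequality then give
$$\|J(\square_{2^k};a/\bar a)\|_{p_0}\le d\delta'+C2^{-(k-k_0)d/2},\qquad k\ge k_0.$$
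Insert this in (4.5) for $a/\bar a$. The terms belonging to sides below $2^{k_0}$ tend to zero as $k\to\infty$, uniformly in $a$. Taking $\delta'$ small and $k$ large proves the lemma. ∎

From now on fix $1\le n\le N$ and $t\in[0,1]$. Put $\xi_i'=\xi_{h,i}$ for $i<n$, $\xi'_n=t\xi_{h,n}$, and $\xi_i'=0$ for $i>n$. These layers satisfy (L1)–(L3). For dyadic $r\ge h$ let
$$w=\xi_{h,n},\qquad a_r=\exp\Big(\gamma\sum_{2^{-i}\le r}\xi'_i\Big).$$
All constants below are independent of $n$ and $t$.

**Lemma 4.3.** *For every $\delta\in(0,1]$ there is $\gamma_1>0$ such that, for $\gamma\le\gamma_1$ and $h\le r\le1/2$, there are constants $\bar a_r>0$ with $\|\mathcal J(\square_r;a_r/\bar a_r)\|_{p_0}\le\delta$.*

*Proof.* Take $R=R(\delta/2,d)$ from Lemma 4.2, and let
$$S=\gamma\sup_{\square_r}\Big|\sum_{r/R<2^{-i}\le r}\xi_i'\Big|.$$
By (L3), $\|e^S-1\|_{p_0}\le C_R\gamma$ for small $\gamma$. If $r<Rh$, take $\bar a_r=1$ and apply Lemma 2.4(d). Otherwise, by induction, Lemma 4.2 applies to $a_{r/R}/\bar a_{r/R}$ and gives $\bar a_r$ with $\|\mathcal J(\square_r;a_{r/R}/\bar a_r)\|_{p_0}\le\delta/2$. This variable is independent of $S$. Lemma 2.4(d) therefore yields
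$$\|\mathcal J(\square_r;a_r/\bar a_r)\|_{p_0}\le(1+C_R\gamma)\delta/2+2dC_R\gamma\le\delta$$
for small $\gamma$. ∎

The next two lemmas are deterministic. For a power of two $M\ge32$, put
$$Q=[-2M,2M]^d,\qquad\mathcal X=\mathbb Z^d\cap[-M,M]^d,\qquad U_x=x+[-2,2]^d,\qquad X^x_\ell=X_\ell^{U_x}.$$
We extend $X_\ell^x$ to complex $\ell$ by linearity. Fix a smooth $\chi\ge0$, supported in $[-1,1]^d$ and invariant under the symmetries of that cube, whose integer translates $\chi_x$ sum to one. A complex function $g$ on $Q$ is *$L$-admissible* if $|\operatorname{Im}g|\le1$ and $\sup|g|+M\operatorname{Lip}g\le L$.

**Lemma 4.4.** *For every $L$ there is $C_L$ such that, for every $M$, there is $\delta\in(0,1]$ with the following property. Suppose that $h\le\delta$ and that $\mathcal J(\square)\le\delta$ for all unit cubes in $Q$.*

*(a) For all $x\in\mathcal X$, $\big|\int^h_{U_x}\chi_xaDX^x_{e_i}DX^x_{e_j}-\delta_{ij}\big|\le1/M$.*

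*(b) If $g$ is $L$-admissible and $u$ is $e^ga$-harmonic in $Q$ with $\mathcal E_Q(u)\le M^d$, there is $P:\mathcal X\to\mathbb C^d$ such that*
$$|P(x)|\le C_L,\qquad|P(x)-P(y)|\le C_L\Big(\frac{|x-y|}M\Big)^{1/2},\qquad\mathcal E_{U_x}(u-X^x_{P(x)})\le\frac{C_L}M.$$

*Proof.* Fix $M$. It suffices to show that any sequence of data with $\delta_k\to0$ has a subsequence along which the conclusions eventually hold, with $C_L$ depending only on $L$ and $d$.

Let $u_k$ have mean zero, and put $F_k=e^{g_k}a_kDu_k$. By (4.2) we may assume that $g_k\to g$ uniformly, that $u_k\to u$ weakly in $H^{3/4}$ and strongly in $H^{1/4}$, and that $\bar F_k\to F$ weakly in $H^{-1/4}$. The means of $\nabla u_k$ and $\bar F_k$ over each fixed dyadic cube then converge. On such a cube $\mathbf A,\mathbf B\to I$. Lemma 2.4(b) therefore gives $\|\nabla u\|_{L^2(Q)}^2\le\liminf\mathcal E_Q(u_k)\le M^d$ and $F\in L^2(Q)$.

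On a cube $\square$ of side $2^{-j}$, write $|\square|\,\ell\cdot\langle F_k\rangle_\square=\int^h_\square F_kDX^\square_\ell$. Freeze $g_k$ at the centre of $\square$ and use the last inequality of Lemma 2.4(b). In the limit we obtain
$$\|\Pi_jF-e^g\Pi_j\nabla u\|_{L^2(Q)}\le C_{L,M}2^{-j},$$
so $F=e^g\nabla u$. By Lemma 4.1, $\nabla\cdot F=0$, that is, $\Delta u=-\nabla g\cdot\nabla u$. Interior $W^{2,q}$ estimates on the scale $M$ show that $P=\nabla u$ satisfies the first two bounds in (b) on $[-3M/2,3M/2]^d$.

Apply (4.3) with $v$ the complex conjugate of $u_k$. For every test function $\eta$,
$$\int^h_Q\eta e^{g_k}a_k|Du_k|^2\to\int_Q\eta e^g|\nabla u|^2.$$
Hence the measures $a_k|Du_k|^2$ converge vaguely to $|\nabla u|^2dx$, and $\mathcal E_{U_x}(u_k)\to\int_{U_x}|\nabla u|^2$. Since $J(U_x)\le\delta_k$, expanding the square and using Lemma 2.4(b) gives
$$\mathcal E_{U_x}(u_k-X^x_{P(x)})\to\int_{U_x}|\nabla u-P(x)|^2\le C_L/M.$$
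This proves (b), after enlarging $C_L$.

For (a), apply the same argument on $U_x$ to $X^x_{e_i}$, with $g=0$. The limit has mean gradient $e_i$ and mean square gradient at most one, so its gradient equals $e_i$. Then (4.3) and $\int\chi=1$ give (a). ∎

**Lemma 4.5.** *Let $x\in\mathcal X$, and suppose that $\mathcal J(\square)\le1$ for every unit cube of $Q$ not contained in $x+[-8,8]^d$. If $g$ is $L$-admissible and $u$ is $e^ga$-harmonic in $Q$, then*
$$\mathcal E_{U_x}(u)\le\frac{C_L}{\log M}\,\mathcal E_Q(u).$$

*Proof.* For $8\le2^j\le M/2$, let $V_j$ be the region between the cubes $x+[-2^j,2^j]^d$ and $x+[-2^{j+1},2^{j+1}]^d$. It consists of cubes of side $2^j$, and these have $\mathcal J\le1$ by subadditivity. Rescale by $2^{-j}$. Apply (4.2) and (4.3) with $F=e^gaDu$, with $v$ the conjugate of $u$ minus its mean on $V_j$, and with $\eta\geq0$ equal to one on the inner cube. Since $\operatorname{Re}e^g\ge e^{-L}\cos1$, we get $\mathcal E_{U_x}(u)\le C_L\mathcal E_{V_j}(u)$. Now sum over $j$. ∎

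We now define the weak norm in which the layer $w$ is measured. Let $x$ be a grid point, $c\in\mathbb R$, and $U=x+[-2r,2r]^d$. Let $\mathcal D_r(x;c)$ be the least constant such that
$$\Big|\int^h_U\eta\,(w-c)\,e^ga_r\,Du\,Dv\Big|\le\mathcal D_r(x;c)\,(\sup|\eta|+r\operatorname{Lip}\eta)(1+r\operatorname{Lip}g)\,\mathcal E_U(u;|e^g|a_r)^{1/2}\mathcal E_U(v;|e^g|a_r)^{1/2}\tag{4.7}$$
holds for:

- all Lipschitz $\eta$ supported in $x+[-r,r]^d$;
- all complex Lipschitz $g$ on $U$ with $|\operatorname{Im}g|\le1$;
- all $u,v$ that are $e^ga_r$-harmonic in $U$.

Clearly $\mathcal D_r(x;c)\le\sup_U|w-c|$. This variable depends only on $w$ and $a_r$ in $U$, it is unchanged if $a_r$ is multiplied by a constant, and its law does not depend on $x$. The factor $e^g$ stands for the coarser layers. We allow complex $g$ in order to use Cauchy estimates.

**Lemma 4.6.** *There are powers of two $M,R_0$, an exponent $p\ge\max(8,d)$, and $\gamma_2,C>0$ with the following property. If $\gamma\le\gamma_2$ and $R_02^{-n}\le r\le1/(8M)$, then for every $c\in\mathbb R$ there is $c'\in\mathbb R$ such that*
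$$\|\mathcal D_{Mr}(0;c')\|_p\le\tfrac12\|\mathcal D_r(0;c)\|_p,\qquad|c'-c|\le C\|\mathcal D_r(0;c)\|_p.$$

*Proof.* We shall choose a large number $\lambda_0$, then $M$, and finally $\gamma_2$. Put $L=3\lambda_0+2$ and $p=\lceil d\log_2(2M+1)\rceil$, and assume $M\ge4L$. Take $\delta$ from Lemma 4.4 and $R_0\ge1/\delta$. Constants $C$ in this proof depend only on $d$, and constants $C_L$ only on $d$ and $L$.

Rescale so that $r=1$, and put $a=a_r/\bar a_r$. Write
$$\mathcal D_x=\mathcal D_r(x;c),\qquad\mathcal D^*=\max_{x\in\mathcal X}\mathcal D_x,\qquad\varepsilon=\|\mathcal D_0\|_p.$$
The choice of $p$ gives $\|\mathcal D^*\|_p\le2\varepsilon$. The pair $(a,w)$ has range of dependence $3$. It is independent of $\Xi=\log(a_{Mr}/a_r)$, and
$$\Lambda=\sup_Q|\Xi|+M\operatorname{Lip}_Q\Xi\quad\text{satisfies}\quad\|\Lambda\|_p\le C_M\gamma.$$
Call a unit cube *bad* if $\mathcal J>\delta$. Let $\mathcal B$ be the event that $Q$ contains a bad cube. By Lemma 4.3 and Markov's inequality, $\mathbb P(\mathcal B)$ can be made arbitrarily small by decreasing $\gamma_2$.

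Define random matrices
$$b_{ij}(x)=\mathbf 1_{\{U_x\text{ contains no bad cube}\}}\int^h_{U_x}\chi_x(w-c)\,a\,DX^x_{e_i}DX^x_{e_j}.$$
They are stationary, have finite range of dependence, and satisfy $|b(x)|\le C\mathcal D_x$. By symmetry, $\mathbb Eb(x)=\beta I$ with $\beta$ real and $|\beta|\le C\varepsilon$. We set $c'=c+\beta$.

Consider data $\eta,g,u,v$ for (4.7) on the scale $M$, with $\sup|\eta|+M\operatorname{Lip}\eta=1$. We may assume $\operatorname{Re}g(0)=0$. Put $g'=g+\Xi$ and $\lambda=1+M\operatorname{Lip}g$. The functions $u,v$ are $e^{g'}a$-harmonic in $Q$. Let
$$\mathcal N=\mathcal E_Q(u;|e^{g'}|a)^{1/2}\mathcal E_Q(v;|e^{g'}|a)^{1/2},$$
and let $\mu_x\mathcal N$ be the same expression on $U_x$. Then $\mu_x\le1$ and $\sum_x\mu_x\le C$. Define
$$T_x=\int^h_Q\eta\chi_x(w-c)e^{g'}aDuDv,\qquad T'_x=\int^h_Q\eta\chi_xe^{g'}aDuDv.$$
We must bound
$$\mathcal R=\frac1{\lambda\mathcal N}\Big|\sum_{x\in\mathcal X}(T_x-\beta T'_x)\Big|$$
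by a random variable that does not depend on the data. We have $|\sum_xT'_x|\le\mathcal N$, and (4.7) on the scale $1$ gives
$$|T_x|\le C\mathcal D_x\Big(1+\frac{\lambda+\Lambda}M\Big)\mu_x\mathcal N.\tag{4.8}$$

*Case 1: $\lambda\ge\lambda_0$ or $\Lambda>1$.* Summing (4.8) gives
$$\mathcal R\le C(\mathcal D^*+|\beta|)(\lambda_0^{-1}+M^{-1}+\Lambda).$$
By independence, the right side has $L^p$ norm at most
$$C\varepsilon\,(\lambda_0^{-1}+M^{-1}+\|\Lambda\|_p).\tag{4.9}$$
In the remaining cases $\lambda<\lambda_0$ and $\Lambda\le1$, so $g'$ is $L$-admissible.

*Case 2: $\mathcal B$ occurs.* Let $\mathcal B_x\subset\mathcal B$ be the event that some bad cube of $Q$ is not contained in $x+[-8,8]^d$. This event is independent of $\mathcal D_x$. On $\mathcal B$ there are at most $17^d$ points $x$ for which $\mathcal B_x$ fails. For these points Lemma 4.5 gives $\mu_x\le C_L/\log M$. Hence, by (4.8),
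$$\mathcal R\le\frac{C_L\mathcal D^*}{\log M}+C_L\sum_{x\in\mathcal X}\mathcal D_x\mathbf 1_{\mathcal B_x}+|\beta|\mathbf 1_{\mathcal B}.$$
The right side has $L^p$ norm at most
$$C_L\varepsilon\,\big((\log M)^{-1}+M^d\,\mathbb P(\mathcal B)^{1/p}\big).\tag{4.10}$$

*Case 3: $\mathcal B$ does not occur.* Normalize $\mathcal E_Q(u;a)=\mathcal E_Q(v;a)=M^d$, so that $\mathcal N\ge M^d/C_L$. Let $P$ and $P'$ be given by Lemma 4.4(b) for $u$ and $v$. In particular, $u$ and $v$ have energy at most $C_L$ on each $U_x$.

Fix $x$ and put $\tilde g=g'-g'(x)$. For complex $z$ with $|z|\le M/(2L)$, both $|z\tilde g|$ and $\operatorname{Lip}(z\tilde g)$ are at most one on $U_x$. Let $u_z$ and $v_z$ be the $e^{z\tilde g}a$-harmonic functions in $U_x$ with the boundary values of $u$ and $v$. By the Lax–Milgram lemma they exist, are analytic in $z$, and have energy at most $C_L$. Moreover, $u_1=u$ and $v_1=v$.

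By (4.7), the analytic function
$$\Phi(z)=\int^h_{U_x}\eta\chi_x(w-c)e^{z\tilde g}aDu_zDv_z$$
is bounded by $C_L\mathcal D_x$ on this disc. The Schwarz lemma gives
$$|\Phi(1)-\Phi(0)|\le C_L\mathcal D_x/M,\qquad\mathcal E_{U_x}(u-u_0)+\mathcal E_{U_x}(v-v_0)\le C_L/M^2.$$
Thus $u_0-X^x_{P(x)}$ and $v_0-X^x_{P'(x)}$ are $a$-harmonic in $U_x$, with energy at most $C_L/M$. We may therefore use (4.7) with $g=0$ to replace $u_0$, $v_0$ and $\eta$ in $\Phi(0)$ by $X^x_{P(x)}$, $X^x_{P'(x)}$ and $\eta(x)$. Put $\Psi(x)=\eta(x)e^{g'(x)}P(x)\otimes P'(x)$. Since $T_x=e^{g'(x)}\Phi(1)$, we obtain
$$|T_x-\Psi(x):b(x)|\le C_L\mathcal D_xM^{-1/2}.$$
Lemma 4.4 and the Cauchy–Schwarz inequality also give
$$|T_x'-\Psi(x):I|\le C_LM^{-1/2}.$$

The function $\Psi$ is bounded by $C_L$, and it varies by at most $C_LM^{-1/4}$ over distances of order $M^{1/2}$. Partition $\mathcal X$ into $O(M^{d/2})$ blocks $\mathcal Y$ of diameter $O(M^{1/2})$. Then
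$$\mathcal R\le C_LM^{-1/4}(\mathcal D^*+|\beta|)+C_LM^{-d}\sum_{\mathcal Y}\Big|\sum_{x\in\mathcal Y}(b(x)-\beta I)\Big|.$$
Each inner sum splits into boundedly many sums of independent centred variables. By the Marcinkiewicz–Zygmund inequality, its $L^p$ norm is at most $C\sqrt p\,M^{d/4}\varepsilon$. The right side therefore has $L^p$ norm at most
$$C_L\varepsilon\,(M^{-1/4}+\sqrt p\,M^{-d/4}).\tag{4.11}$$

It follows that $\|\mathcal D_{Mr}(0;c')\|_p$ is at most the sum of (4.9), (4.10) and (4.11). Choose $\lambda_0$ large, then $M$ large, recalling that $p=O(\log M)$, and then $\gamma_2$ small. This makes the sum at most $\varepsilon/2$. ∎

*Proof of Theorem 3.1.* We return to the original unit of length. Let $\theta=1/(4\log_2M)$, and suppose first that $n$ exceeds a suitable constant $n_0$.

For $r_1=R_02^{-n}$, condition (L3) gives $\|\mathcal D_{r_1}(0;0)\|_p\le C$. Iterate Lemma 4.6 until the scale $r$ satisfies $2^{-\theta n}/M<r\le2^{-\theta n}$. This takes at least $3\theta n-C$ steps. We obtain a constant $c=c(n,t)$ with $|c|\le C$ and $\|\mathcal D_r(0;c)\|_p\le C2^{-3\theta n}$. Since $p\ge d$,
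$$\Big\|\max_{x\in r\mathbb Z^d}\mathcal D_r(x;c)\Big\|_p\le C2^{-2\theta n}.\tag{4.12}$$
All the choices are given by explicit expectations, so $c$ is a Borel function of $t$. For $n\le n_0$ put $c=0$.

Define
$$\tilde\rho_{n,t}=\exp\Big(\gamma\sum_{i=1}^{n-1}\int_0^1c(i,s)\,ds+\gamma\int_0^tc(n,s)\,ds\Big),\qquad\tilde a=\frac{e^{\gamma(\phi_{h,n-1}+tw)}}{\tilde\rho_{n,t}},$$
and put $\kappa=\sup(\tilde a+\tilde a^{-1})$. By (2.1) and Jensen's inequality, for $\gamma\le1/8$,
$$\|\kappa\|_8\le Ce^{C\gamma n}.\tag{4.13}$$
For real $f\in H$ and $u=G_h[\tilde a]f$, we have $\mathcal E_{\mathbb T}(u;\tilde a)\le C\kappa\|f\|^2$ and, for almost every $t$,
$$\frac d{dt}(f,G_h[\tilde a]f)=-\gamma\int^h_{\mathbb T}(w-c)\,\tilde a\,|Du|^2.\tag{4.14}$$

Let $n>n_0$. For $x\in r\mathbb Z^d$, let $u_x$ be $\tilde a$-harmonic in $U=x+[-2r,2r]^d$ and equal to $u$ on its boundary. The Poincaré inequality gives
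$$\mathcal E_U(u-u_x)\le Cr^2\kappa\|f\|_{L^2(U)}^2,\qquad\mathcal E_U(u_x)\le\mathcal E_U(u).$$
Insert the partition of unity $\chi((\cdot-x)/r)$ in (4.14), replace $u$ by $u_x$ in each term, and apply (4.7) with $g=\gamma\sum_{2^{-i}>r}\xi_i'$. This yields
$$\Big\|\frac d{dt}G_h[\tilde a]\Big\|_{L(H)}\le C\kappa\Big((1+r\operatorname{Lip}g)\max_x\mathcal D_r(x;c)+r\sup_{\mathbb T}|w-c|\Big).$$
By (L3) and a union bound, $r\operatorname{Lip}g$ and $\sup_{\mathbb T}|w|$ have $L^8$ norms at most $C(1+n)$. By (4.12) and (4.13), the right side has $L^2$ norm at most $C(1+n)e^{C\gamma n}2^{-\theta n}$. For $n\le n_0$ the same bound follows directly from (4.14).

Let $\tilde G_n$ be $G_h[\tilde a]$ at $t=1$, and let $\tilde G_0=G_h[e^{\gamma\phi_{h,0}}]$. Put $\vartheta=\theta/2$ and take $\gamma_0$ small. Integrating in $t$ and summing over the layers gives
$$\|\tilde G_n-\tilde G_j\|_{L^2(\Omega;L(H))}\le C2^{-\vartheta j},\qquad0\le j\le n\le N.$$
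The numbers $m_n=\mathbb E(f_0,\tilde G_nf_0)$ are therefore bounded. By (4.13), $m_j\ge C^{-1}e^{-C\gamma j}$, and hence
$$m_n\ge C^{-1}e^{-C\gamma j}-C2^{-\vartheta j},\qquad n\ge j.$$
For $\gamma_0$ small and one fixed large $j$, these two lower bounds show that $m_n\ge1/C$ for all $n$. Since $G_{h,n}=\tilde G_n/m_n$, part (a) follows.

For (b), suppose that conductances $a_h$ converge uniformly to a positive continuous function $a$. Then $G_h[a_h]\to G_0[a]$ in $L(H)$. Indeed, for weakly convergent right-hand sides the discrete solutions have bounded energy, so by Rellich's theorem they converge in $L^2$ to the weak solution. Together with (L4) and (2.1), this gives $G_{h,n}\to G_{0,n}$ in $L^2(\Omega;L(H))$ for each fixed $n$. By (a), the operators $G_{0,n}$ converge at the stated rate to some $G$, and
$$\limsup_{h\to0}\|G_h-G\|_{L^2(\Omega;L(H))}\le C2^{-\vartheta n}\quad\text{for every }n.$$

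As a norm limit, $G$ is compact and selfadjoint. By the Borel–Cantelli lemma and (2.1), for small $\gamma_0$, almost surely and for all large $n$,
$$(f,Gf)\ge(f,G_{0,n}f)-2^{-\vartheta n/2}\|f\|^2\ge2^{-\vartheta n/4}\|f\|_{H^{-1}}^2-2^{-\vartheta n/2}\|f\|^2\quad\text{for all }f\in H.$$
If $f\ne0$, the right side is positive for large $n$. ∎

## References

1. S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
2. S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. *Invent. Math.*, 2025.
3. S. Armstrong, T. Kuusi and J.-C. Mourrat. *Quantitative Stochastic Homogenization and Large-Scale Regularity*. Springer, 2019.
4. S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.* 49, 2016.
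5. Ø. S. Auestad, G.-A. Fuglstad, E. R. Jakobsen and A. Lang. Finite element approximation of parabolic SPDEs with Whittle–Matérn noise. arXiv:2406.11041.
6. R. Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. *Probab. Theory Related Fields* 157, 2013.
7. R. Bauerschmidt, D. Brydges and G. Slade. *Introduction to a Renormalisation Group Method*. Springer, 2019.
8. M. Biskup, J. Ding and S. Goswami. Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field. *Comm. Math. Phys.* 373, 2020.
9. D. Carpentier and P. Le Doussal. Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models. *Phys. Rev. E* 63, 2001.
10. J. Charrier, R. Scheichl and A. L. Teckentrup. Finite element error analysis of elliptic PDEs with random coefficients and its application to multilevel Monte Carlo methods. *SIAM J. Numer. Anal.* 51, 2013.
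11. N. Clozeau, A. Gloria and S. Qi. Quantitative homogenization for log-normal coefficients. arXiv:2403.00168.
12. J. Ding and J. Wang. Tightness for random walks driven by the two-dimensional Gaussian free field at high temperature. Preprint, 2024.
13. C. Garban, R. Rhodes and V. Vargas. Liouville Brownian motion. *Ann. Probab.* 44, 2016.
14. T. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158, 1988.
15. A. L. Teckentrup, R. Scheichl, M. B. Giles and E. Ullmann. Further analysis of multilevel Monte Carlo methods for elliptic PDEs with random coefficients. *Numer. Math.* 125, 2013.

## Appendix A. Proof of Lemma 2.2

We use the finite range decomposition of [6]. Let $F\ge0$ be an even Schwartz function with $\hat F$ supported in $[-1,1]$ and $\int_0^\infty tF(t)\,dt=1$. For $\zeta=2-2\cos\omega$ with $0<\omega<\pi$, put
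$$P_t(\zeta)=\sum_{m\in\mathbb Z}F(t(\omega-2\pi m)).$$
By Poisson summation, $P_t$ is a polynomial in $\zeta$ of degree at most $t$, and it equals $\hat F(0)/(2\pi t)$ for $t\le1$. Moreover,
$$\int_0^\infty tP_t(\zeta)\,dt=\sum_m(\omega-2\pi m)^{-2}=\zeta^{-1}.$$
Let $L_h=I-\Delta_h$ and
$$C_{h,n}=\frac14\int_{I_n}s\,P_{s/h}(h^2L_h/4)\,ds,$$
where $I_0=(1/2,\infty)$, $I_N=(0,h]$, and $I_n=(2^{-n-1},2^{-n}]$ otherwise. These operators are nonnegative, commute, and sum to $L_h^{-1}$. For $n\ge1$ the kernel of $C_{h,n}$ vanishes at distances greater than $2^{-n}$. For every $q$, the rapid decay of $F$ gives the symbol bound
$$0\le\hat C_{h,n}(k)\le C_q4^{-n}(1+4^{-n}|k|^2)^{-q},\qquad k\in2\pi\mathbb Z^2,\quad|k|\le\pi/h.\tag{A.1}$$
For fixed $n$ and $k$, the symbol converges as $h\to0$ to $\frac14\int_{I_n}sF(s\sqrt\lambda/2)\,ds$, where $\lambda$ is the symbol of $I-\Delta$ at $k$. These limits sum to $1/\lambda$.

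Let $W_0',W_1',\dots$ be independent white noises, independent of $W$. Put $\Theta_n=(L_hC_{h,n})^{1/2}$, so that $\sum_n\Theta_n^2=I$, and define
$$V_n=\pi_hW'_n+\Theta_n\Big(\pi_hW-\sum_m\Theta_m\pi_hW_m'\Big).$$
Computing covariances shows that the $V_n$ are independent discrete white noises. Also, $\sum_n\Theta_nV_n=\pi_hW$. Let $\xi_{h,n}$ be the bilinear interpolant of $C_{h,n}^{1/2}V_n$. These layers are independent, and their sum interpolates $L_h^{-1/2}\pi_hW$.

Property (L1) is clear. Property (L2) holds because interpolation increases the range by at most $2h$. By (A.1), the derivatives of order $j$ of the trigonometric interpolant of $C_{h,n}^{1/2}V_n$ have standard deviation at most $C_j2^{nj}$. The Sobolev inequality and Gaussian concentration then give (L3).

Finally, fix $k$. The unit vectors $(\hat\Theta_m(k))_m$ converge coordinatewise to a unit vector, and hence converge in $\ell^2$. Each Fourier coefficient of $C_{h,n}^{1/2}V_n$ therefore converges in $L^2(\Omega)$. For fixed $n$, (A.1) provides a summable majorant, which proves (L4). ∎

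## Appendix B. Proof of Corollary 3.2

Let $\psi(x)=e^{-1/x}$ for $x>0$, and $\psi(x)=0$ otherwise. On $H$, the semigroup of $Z^h$ is $\psi(G_h/t)$. Since $\psi'$ has an integrable Fourier transform,
$$\|\psi(G'/t)-\psi(G''/t)\|\le Ct^{-1}\|G'-G''\|\tag{B.1}$$
for bounded selfadjoint $G'$ and $G''$. By Theorem 3.1(b), the semigroups converge to $\psi(G/t)$. Extended to fix constants, this is a symmetric Markov semigroup, and it is strongly continuous because $G$ is injective. The conditional finite dimensional distributions thus converge in probability. It remains to show that the laws of $Z^h$, averaged over the layers, are tight with continuous limits.

Let $Z^{h,n}$ be the walk associated with $G_{h,n}$, and let $\kappa_n$ be the supremum of its normalized conductances. By (2.1) and Theorem 3.1(a), $\|\kappa_n\|_8\le Ce^{C\gamma n}$.

For smooth $\varphi$, the forward–backward decomposition [14] writes $\varphi(Z_t^{h,n})-\varphi(Z^{h,n}_0)$ as half the difference of a forward and a backward martingale. Both have jumps of size $O(h)$, occurring at rate at most $C\kappa_nh^{-2}$. The Burkholder–Rosenthal inequality gives
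$$\mathbb E\operatorname{dist}(Z^{h,n}_t,Z^{h,n}_0)^8\le C\,\mathbb E\big[(\kappa_nt)^4+h^6\kappa_nt\big].\tag{B.2}$$

Let $h^4\le t\le1$ and $\lambda=t^{1/8}$. Put $A=(d+3)/\vartheta$ and $n=\min(N,\lceil A\log_2(1/t)\rceil)$. For small $\gamma_0$ we have $\mathbb E\kappa_n^4\le Ct^{-1/4}$. Partition the grid into $O(\lambda^{-d})$ sets of diameter at most $\lambda$, and apply (B.1) to the transition probabilities out of each set. This gives
$$\mathbb P(\operatorname{dist}(Z_t^h,Z_0^h)\ge3\lambda)\le\mathbb P(\operatorname{dist}(Z^{h,n}_t,Z^{h,n}_0)\ge\lambda)+C\lambda^{-d}t^{-1}\,\mathbb E\|G_h-G_{h,n}\|.$$
The last term vanishes if $n=N$, and is at most $Ct^2$ otherwise. By (B.2) and $h^6\le t^{3/2}$, the first term on the right is at most $Ct^{5/4}$.

Fix a time horizon $T$. By stationarity and a union bound, outside an event of probability $C_T2^{-k_0/4}$, every dyadic increment of duration $2^{-k}\in[h^4,2^{-k_0}]$ is at most $3\cdot2^{-k/8}$. The probability that one of the dyadic intervals of length $h^4$ contains three or more jumps is at most
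$$C_Th^{-4}\,\mathbb E(\kappa_Nh^2)^3,$$
which tends to zero for small $\gamma_0$. Dyadic chaining now gives tightness and the continuity of all limits. ∎
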